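\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}[Le]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{\bf Polynomial Projections, Lagrange and Markov Dynamical Spectra
for Chaotic Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

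\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that almost every polynomial map of sufficiently high degree
into $\RR^m$ sends a given Borel set of Hausdorff dimension greater than $m$ onto
a set with non-empty interior. We deduce that, for every attractor with a chaotic
hyperbolic SRB measure, in any dimension, the Lagrange and Markov spectra of
almost every smooth function contain intervals. The dynamics is not perturbed, so
the result applies to the attractor of the Lorenz equations.
\end{abstract}

\section{Introduction}

The system
\begin{equation}\label{lorenz}
\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z
\end{equation}
goes back to Lorenz \cite{Lo}. Its attractor was first understood through the
geometric models of \cite{ABS,GW}, and Tucker \cite{Tu} later proved that
\eqref{lorenz} itself has a singular-hyperbolic attractor. Lorenz studied the
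orbits by recording the successive maxima of one coordinate. The dynamical
spectra record the possible maxima of an observable over infinite time. If
$\phi=(\phi^t)$ is a diffeomorphism ($t\in\ZZ$) or a flow ($t\in\RR$) on a
manifold $M$, $\Lambda$ is a compact invariant set and $f$ is continuous, the
\emph{Lagrange} and \emph{Markov spectra} are
\[
\cL(\Lambda,f)=\Big\{\limsup_{t\to+\infty}f(\phi^tx):x\in\Lambda\Big\},\qquad
\cM(\Lambda,f)=\Big\{\sup_{t}f(\phi^tx):x\in\Lambda\Big\}.
\]
One always has $\cL\subset\cM$. The classical spectra of Diophantine
approximation arise in the same way from the shift on continued fractions. Hall
\cite{Ha} proved that they contain a half-line by finding an interval in a sum of
two Cantor sets. It is natural to ask which chaotic systems have intervals in
their spectra.

Moreira and Roma\~na \cite{MR} obtained intervals for typical surface horseshoes
of dimension greater than $1$. Moreira, Pacifico and Roma\~na \cite{MPR} showed
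that geometric Lorenz attractors have dimension greater than $2$. They deduced
that, after a small perturbation of the flow, the spectra contain intervals for
an open and dense set of functions. Rego and Varandas \cite{RV} recently extended
this to three-dimensional attractors modelled on Gibbs--Markov maps, again after
a perturbation. These results rest on the theorem of Moreira and Yoccoz \cite{MY}
on generic pairs of regular Cantor sets. Hence they say nothing about a given
system such as \eqref{lorenz}, and they need two-dimensional cross-sections. In
arbitrary dimension, Bezerra, Moreira and Vieira \cite{BMV} obtained spectra of
positive Hausdorff dimension for typical systems with a horseshoe.

Our first result removes both restrictions. Throughout, $M$ is a closed manifold,
$1\le r\le\infty$, and $\phi$ is a diffeomorphism, or the flow of a vector field,
of class $C^{\max\{2,r\}}$. Equilibria are allowed. Systems on $\RR^d$ are
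included by modifying them outside a large ball. ``Almost every $f\in C^r(M)$''
refers to prevalence (Section~\ref{prev}), and $\dim$ is Hausdorff dimension. For
an ergodic measure $\mu$, let $h(\mu)$ be its entropy, and let $\lambda^+(\mu)$
and $-\lambda^-(\mu)$ be its largest and smallest Lyapunov exponents. It is
\emph{hyperbolic} if it has no zero exponent apart from that of the flow
direction.

\begin{maintheorem}\label{TA}
Let $\Lambda$ be a locally maximal compact invariant set which carries an ergodic
hyperbolic measure $\mu$ of positive entropy with
\begin{equation}\label{hyp}
\frac{h(\mu)}{\lambda^+(\mu)}+\frac{h(\mu)}{\lambda^-(\mu)}>1 .
\end{equation}
Then $\cL(\Lambda,f)$ and $\cM(\Lambda,f)$ have non-empty interior for almost
every $f\in C^r(M)$. In particular this holds whenever $\Lambda$ carries an
ergodic hyperbolic SRB measure with a positive exponent.
\end{maintheorem}

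The theorem applies to the attractor of \eqref{lorenz} and to every
three-dimensional singular-hyperbolic attractor \cite{APPV}. It applies to every
Anosov flow and every non-periodic hyperbolic attractor in any dimension, and to
the H\'enon attracting sets of \cite{BY}. On surfaces the left side of
\eqref{hyp} is the dimension of $\mu$ \cite{Yo}, and the constant $1$ is optimal
(Remark~\ref{sharp}). Hyperbolicity cannot be omitted: Herman \cite{He}
constructed a minimal conservative diffeomorphism of positive metric entropy, and
the spectra of a minimal system are single points.

In place of the Moreira--Yoccoz theorem we use a projection theorem which
involves no dynamics. Let $\cP_D$ be the space of polynomial maps
$\RR^n\to\RR^m$ of degree at most $D$, and put
\[
\pi_P:\RR^n\times\RR^m\to\RR^m,\qquad \pi_P(x,y)=y+P(x).
\]
For $D=1$ these are the linear projections, up to changes of coordinates in the
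target. If $\dim E>m$, almost every linear projection of $E$ has positive
measure, by the theorems of Marstrand and Mattila \cite{Ma}. Peres and Schlag
\cite{PS} obtain interior points when $\dim E>2m$; see \cite{HLS} for recent work
on this problem. Because of Besicovitch sets, the threshold $2$ cannot be lowered
when $m=1$. We show that this obstruction disappears in high degree.

\begin{maintheorem}\label{TB}
Let $E\subset\RR^n\times\RR^m$ be a Borel set, let $0<s<\dim E-m$ and let
$q\ge1$. There is $D_0$, depending only on $n,m,q,s$ and $\dim E$, such that the
following holds for $D\ge D_0$. For all $P\in\cP_D$ outside a set of Hausdorff
dimension at most $\dim\cP_D-q$, there is a non-empty open set $U\subset\RR^m$
such that
\[
\dim\big(E\cap\pi_P^{-1}(t)\big)\ge s\qquad\text{for every }t\in U .
\]
In particular, $\pi_P(E)$ has non-empty interior.
\end{maintheorem}

Applying this to a graph and to a product, we obtain the following.

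\begin{maincorollary}\label{TC}
For all large $D$ and Lebesgue almost every $P\in\cP_D$:
\begin{itemize}
\item[(a)] if $E\subset\RR^n$ is a given Borel set with $\dim E>m$, and
$f:E\to\RR^m$ is a given continuous map, then $(f+P)(E)$ has non-empty interior;
\item[(b)] if $n=m$ and $A,B\subset\RR^m$ are given Borel sets with
$\dim A+\dim B>m$, then $A+P(B)$ has non-empty interior.
\end{itemize}
\end{maincorollary}

Statements like (a) are known for rough random maps, such as fractional Brownian
motions \cite{Kah}. For typical smooth maps, \cite{SY,HK} give the dimension of
the image. Palis conjectured, and Moreira and Yoccoz proved, that the sum of two
generic regular Cantor sets with dimension sum greater than $1$ contains an
interval. Part (b) is an almost sure form of this statement for arbitrary sets in
any dimension. It does not give the stability obtained in \cite{MY}.

Lima and Moreira \cite{LM} found that the spectra of a generic surface horseshoe
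pass abruptly from measure zero to non-empty interior. Our last result gives such
a transition for every horseshoe, and for Lorenz attractors. We say that
$A\subset\RR$ has a \emph{phase transition} at $t_*$ if $A\cap(-\infty,t_*)$ has
Lebesgue measure zero and $A\cap(t_*,t_*+\eps)$ contains an interval for every
$\eps>0$.

\begin{maintheorem}\label{TD}
\begin{itemize}
\item[(a)] Let $H$ be a horseshoe of a surface diffeomorphism with $\dim H>1$, or
of a three-dimensional flow with $\dim H>2$. For almost every $f\in C^r(M)$, each
of $\cL(H,f)$ and $\cM(H,f)$ has a phase transition.
\item[(b)] Let $\Lambda$ be a geometric Lorenz attractor in which both unstable
separatrices of the equilibrium are dense. For almost every $f\in C^r(M)$,
$\cL(\Lambda,f)$ has a phase transition.
\end{itemize}
\end{maintheorem}

Prevalent sets are dense, but need not contain open sets. So these theorems
differ from those of \cite{MR,MPR,RV,LM} in the notion of typical function, and
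we do not prove openness.

The proof of Theorem~\ref{TB} follows one fibre through all scales. Kaufman's
Fourier argument \cite{Kau,PS} shows that the mass near the fibre changes little
from one scale to the next, but only on average. A polynomial of high degree has
independent jets at $k$ separated points. We deduce that, for \emph{every} fibre,
almost all of the change takes place inside $k$ small balls. We discard these
balls and show that a positive mass survives.

Several ingredients have precedents. Independent perturbations of distant pieces
appear in \cite{MY}, and control of all fibres through increments between scales
appears in \cite{SS}. Differences of successive smoothings are summed in $L^1$ in
\cite{JS}. The alternative between separated and clustered contributions
resembles that of \cite{BG}.

\subsection{Organization of the text}
Section~\ref{S2} collects facts about prevalence and horseshoes.
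Section~\ref{S3}, which is independent of it, proves Theorem~\ref{TB}.
Theorem~\ref{TA} is proved in Section~\ref{S4} and Theorem~\ref{TD} in
Section~\ref{S5}.

\section{Preliminary results: prevalence and horseshoes}\label{S2}

\subsection{Prevalence}\label{prev}
A Borel set $\cG\subset C^r(M)$ is \emph{prevalent} if some compactly supported
probability measure gives full mass to every translate of $\cG$. It suffices to
find a linear map $\Phi:\RR^N\to C^r(M)$ such that, for each $f$, we have
$f+\Phi(a)\in\cG$ for Lebesgue almost every $a$. Prevalent sets are dense, and
countable intersections of prevalent sets are prevalent \cite{HSY}. A property
holds for \emph{almost every} $f$ if it holds on a prevalent set.

For example, almost every $f$ has a unique maximum point on a given compact set
$H$. Indeed, this is a $G_\delta$ condition. Embed $M$ in $\RR^N$. The convex
function $a\mapsto\max_H(f+\langle a,\cdot\rangle)$ is differentiable almost
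everywhere, and where it is differentiable, its gradient is the only maximum
point.

\subsection{Horseshoes}\label{hors}
A compact hyperbolic set $H$ without equilibria is \emph{of finite type} if it is
coded by a subshift of finite type $(\Sigma,\sigma)$ in the following sense.
\begin{itemize}
\item For a diffeomorphism, there is a conjugacy $\iota:\Sigma\to H$. We put
$S=M$ and $\tau\equiv1$.
\item For a flow, there are a smooth hypersurface $S$ transverse to the flow and
an embedding $\iota:\Sigma\to H\cap S$ whose image meets every orbit of $H$. The
first return to $\iota(\Sigma)$ is $\iota\omega\mapsto\iota\sigma\omega$, with a
continuous return time $\tau(\omega)$.
\end{itemize}
We write $\widehat H=\iota(\Sigma)$, and call $H$ a \emph{horseshoe} if $\Sigma$
is irreducible and infinite. In discrete time, integrals over time stand for
sums. Put
\[
d^\pm(H)=\sup\{h(\nu)/\lambda^\pm(\nu):\nu\text{ ergodic on }H\}.
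\]

A \emph{majorant} $g^\pm$ is a smooth positive function on $M$ such that
$g^\pm>T^{-1}\log\|D\phi^{\pm T}\|$ for some time $T>0$. If $\nu$ is ergodic and
$\lambda^\pm(\nu)>0$, then subadditivity and the $L^1$ convergence in Kingman's
theorem give
\begin{equation}\label{maj}
\lambda^\pm(\nu)=\inf\Big\{\int g^\pm\,d\nu: g^\pm\text{ a majorant}\Big\}.
\end{equation}

We use Katok's theorem in the following form. If $\mu$ is ergodic and hyperbolic,
$h(\mu)>0$ and $\eps>0$, then there is a horseshoe of topological entropy greater
than $h(\mu)-\eps$. For $C^2$ flows this is due to Lian and Young \cite{LY}. For
diffeomorphisms, the horseshoe can moreover be taken in the $\eps$-neighbourhood
of $\supp\mu$, with the exponents of all its ergodic measures $\eps$-close to
those of $\mu$; see \cite{Kat} and \cite[Theorem 3.3]{ACW}.

\begin{Le}\label{fat}
If $\Lambda$ and $\mu$ are as in Theorem~\ref{TA}, then $\Lambda$ contains a
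horseshoe $H$ with $d^-(H)+d^+(H)>1$.
\end{Le}

\begin{proof}
For diffeomorphisms this follows from the statement just quoted and local
maximality. For the flow of a vector field $X$ we control the exponents by a
change of time. By \eqref{hyp} and \eqref{maj} there are majorants such that
$a=\int g^+d\mu$ and $b=\int g^-d\mu$ satisfy $h(\mu)>ab/(a+b)$. Put
\[
\vartheta=\frac b{a+b},\qquad g=\vartheta^2g^++(1-\vartheta)^2g^-,
\]
so that $\int g\,d\mu=ab/(a+b)$. Let $0\le\chi\le1$ be smooth, equal to $1$ near
$\Lambda$, and supported in an isolating neighbourhood of $\Lambda$.

The field $Y=(\chi/g)X$ preserves the ergodic probability proportional to $g\mu$.
This measure is hyperbolic, since a time change rescales the exponents. By
Abramov's formula its entropy is $h(\mu)/\int g\,d\mu>1$. Hence $Y$ has a
horseshoe $H$ with an ergodic measure of entropy greater than $1$. Since $H$
contains no zero of $Y$, it lies in $\{\chi>0\}$. So $H$ is a horseshoe of $X$,
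and $H\subset\Lambda$.

Let $\nu$ be the corresponding $X$-invariant probability, $A=\int g^+d\nu$ and
$B=\int g^-d\nu$. Abramov's formula gives
\[
h(\nu)>\int\frac g\chi\,d\nu\ge\vartheta^2A+(1-\vartheta)^2B\ge\frac{AB}{A+B}.
\]
Since $\lambda^+(\nu)\le A$ and $\lambda^-(\nu)\le B$, the lemma follows.
\end{proof}

\section{Polynomial projections and proof of Theorem~\ref{TB}}\label{S3}

Let $s'$ be the midpoint of $s$ and $\dim E-m$. By Frostman's lemma there is a
probability $\mu$, with compact support in $E$, such that
\[
\mu(B(z,\rho))\le C\rho^{m+s'}\qquad\text{for all }z\text{ and }\rho>0 .
\]
After an affine change of $x$, we may assume that
$\supp\mu\subset[0,1)^n\times\RR^m$. For $A\subset\RR^n$, let $\mu_A$ be the
restriction of $\mu$ to the column $A\times\RR^m$, and let $|\mu_A|$ be its mass.
Covering a column by balls, we get
\begin{equation}\label{column}
|\mu_{B(x,\rho)}|\le C\rho^{s'}.
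\end{equation}
The constants $C$ never depend on the scale $j$, on the cube $Q$ or on the point
$t$ below. Polynomials carry the Euclidean norm of their coefficients.

\subsection{Slices and errors}
Put $\kappa=\min\{s,1/2\}$ and $\theta=\kappa/(2n)$. For $j\ge1$, let $\cD_j$ be
the partition of $[0,1)^n$ into half-open dyadic cubes of side
$\delta_j=2^{-\lceil\theta j\rceil}$. The centre of $Q$ is $x_Q$. Fix a smooth
$\psi\ge0$ of integral $1$, supported in the unit ball of $\RR^m$, and let
$\psi_j(u)=2^{mj}\psi(2^ju)$. The \emph{slice} at scale $j$ is the measure
\[
\nu_j^P(A)=\int\psi_j(y+P(x))\,d\mu_A(x,y),\qquad A\subset\RR^n .
\]
Thus $\nu_j^{P-t}$ describes the fibre of $\pi_P$ over $t$. For $Q\in\cD_j$
define the \emph{errors}
\begin{align*}
e_Q(P)&=\big|\nu_{j+1}^P(Q)-\nu_j^P(Q)\big|
 +\nu_j^P(Q)\min\big\{1,\delta_j^{-s}\nu_j^P(Q)\big\},\\
\bar e_Q(P)&=\int_{\RR^m}e_Q(P-t)\,dt\le3|\mu_Q| .
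\end{align*}
Cubes are regarded as labelled by their level $j$. Let $g_Q$ stand for either
family, $e_Q$ or $\bar e_Q$. The function $u\mapsto u\min\{1,\delta_j^{-s}u\}$ is
$2$-Lipschitz on $[0,\infty)$, so
\begin{equation}\label{lip}
|g_Q(P)-g_Q(P')|\le C2^{(m+1)j}\,|\mu_Q|\,\sup_Q|P-P'| .
\end{equation}

\begin{claim}\label{c1}
Let $c=\min\{\kappa/4,\ \theta(s'-s)/2\}$. For all $\ell\ge1$ and $R>0$,
\[
\sum_{Q\in\cD_j}\ \int_{V\in\cP_\ell,\ \|V\|\le R}
g_Q\big(V(\cdot-x_Q)\big)\,dV\le C2^{-cj}.
\]
\end{claim}

\begin{proof}
Only a bounded set of $t$ contributes to $\bar e_Q$. So, enlarging $R$, it is
enough to treat $e_Q$. Write $V(u)=a+Au+W(u)$, where $W$ collects the terms of
degree at least $2$, and fix $W$. Let $\mu'$ be the image of $\mu_Q$ under the
uniformly bi-Lipschitz map $(x,y)\mapsto(x-x_Q,\,y+W(x-x_Q))$. For $\eta=\psi_j$
or $\eta=\psi_{j+1}-\psi_j$, put
\[
F(a,A)=\int\eta(v+a+Au)\,d\mu'(u,v).
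\]
Plancherel's theorem gives
\[
\int|F(a,A)|^2da=\int|\hat\eta(\xi)|^2\,|\widehat{\mu'}(A^T\xi,\xi)|^2d\xi .
\]
For $\xi\ne0$, the map $A\mapsto A^T\xi$ sends Lebesgue measure on
$\{\|A\|\le R\}$ to a measure of density at most $C|\xi|^{-n}$, supported in
$\{|\zeta|\le R|\xi|\}$. Suppose that $|\hat\eta(\xi)|^2\le B|\xi|^p$, where
$0\le p<1$. Then
\begin{equation}\label{kauf}
\int_{\|A\|\le R}\int|F|^2\,da\,dA
\le CB\int_{\RR^{n+m}}|w|^{p-n}|\widehat{\mu'}(w)|^2dw\le CB\,I_{m+p}(\mu_Q).
\end{equation}
Here $I_\alpha(\mu_Q)=\iint|z-z'|^{-\alpha}d\mu_Q\,d\mu_Q$, and we used the
Fourier formula for the energy \cite[Lemma 12.12]{Ma}.

For $\eta=\psi_{j+1}-\psi_j$ we have $\hat\eta(0)=0$, and we can take $p=\kappa$
and $B=C2^{-\kappa j}$. Since $\kappa<s'$, we have
$I_{m+\kappa}(\mu_Q)\le C|\mu_Q|$. We apply the Cauchy--Schwarz inequality on the
bounded parameter domain, and then in $Q$. The first terms of the $e_Q$
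contribute at most
\[
C\sum_Q\big(2^{-\kappa j}|\mu_Q|\big)^{1/2}
\le C2^{-\kappa j/2}\delta_j^{-n/2}\le C2^{-\kappa j/4}.
\]

For $\eta=\psi_j$ take $p=0$ and $B=1$. A ball of radius $\rho\ge\delta_j$ has
$\mu_Q$-measure at most $C(\rho/\delta_j)^m\delta_j^{m+s'}=C\rho^m\delta_j^{s'}$.
Summing over dyadic $\rho$, and using the Frostman bound for $\rho<\delta_j$, we
find $I_m(\mu_Q)\le Cj\delta_j^{s'}|\mu_Q|$. The second term of $e_Q$ is at most
$\delta_j^{-s}F^2$. By \eqref{kauf}, these terms contribute at most
$Cj\delta_j^{s'-s}$. Integrating in $W$ finishes the proof.
\end{proof}

\subsection{Independence of jets}
Let $J_xP\in\cP_\ell$ be the Taylor polynomial of degree $\ell$ of
$u\mapsto P(x+u)$ at $0$.

\begin{claim}\label{c2}
Given $k,\ell\ge1$ there is $A_*=A_*(k,\ell,n,m)>0$ with the following property.
Let $D\ge2k\ell$, and let $x_1,\dots,x_k\in[0,1]^n$ have mutual distances at
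least $\rho\in(0,1]$. Then the map $P\mapsto(J_{x_1}P,\dots,J_{x_k}P)$ sends
Lebesgue measure on $\{P\in\cP_D:\|P\|\le R\}$ to a measure of density at most
$C\rho^{-A_*}$, supported in a ball of radius $CR$ about the origin.
\end{claim}

\begin{proof}
Let $w_i(x)=\prod_{l\ne i}|x-x_l|^{2\ell}$. Its $\ell$-jet vanishes at $x_l$ for
$l\ne i$, and $w_i(x_i)\ge\rho^{2k\ell}$. Given $V_1,\dots,V_k\in\cP_\ell$, let
$W_i$ be the Taylor polynomial of degree $\ell$ of $V_i(u)/w_i(x_i+u)$ at $0$.
Then $P(x)=\sum_iw_i(x)W_i(x-x_i)$ has degree at most $2k\ell$ and satisfies
$J_{x_i}P=V_i$. This defines a linear right inverse of the jet map, of norm at
most $C\rho^{-A_0}$ with $A_0=2k\ell(\ell+1)$. So the singular values of the jet
map are at least $C^{-1}\rho^{A_0}$, and $A_*=A_0k\dim\cP_\ell$ works.
\end{proof}

We now fix the parameters, in this order. Choose $\ell$ and $k$ with
\[
\theta(\ell+1)\ge m+2,\qquad ck/2\ge1+(m+2)(q+m).
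\]
Put $\beta=\min\{1/A_*,\theta/2\}$. Let $D\ge D_0:=2k\ell$ and $N=\dim\cP_D$.
Call a family $\cX\subset\cD_j$ \emph{thin} if its union is covered by at most
$k$ balls of radius $2\cdot2^{-\beta j}$.

\begin{claim}\label{c3}
For all $P\in\cP_D$ outside a set of dimension at most $N-q$, there is $j_0$ with
the following property. For all $j\ge j_0$ and all $t\in\RR^m$ there are thin
families $\cX_j(t),\bar\cX_j\subset\cD_j$ such that
\[
\sum_{Q\in\cD_j\setminus\cX_j(t)}e_Q(P-t)\le2^{-cj/2},\qquad
\sum_{Q\in\cD_j\setminus\bar\cX_j}\bar e_Q(P)\le2^{-cj/2}.
\]
\end{claim}

\begin{proof}
Fix $R$ and one of the two families $g_Q$. Let $B_j(R)$ be the set of $P$ with
$\|P\|\le R$ such that $\sum_{Q\notin\cX}g_Q(P)>2^{-cj/2}$ for every thin
$\cX\subset\cD_j$. Put
\[
\rho_j=2^{-(m+2)j},\qquad h_Q(P)=g_Q\big((J_{x_Q}P)(\cdot-x_Q)\big).
\]
If $\|P\|\le R$ and $\|P'-P\|\le\rho_j$, then \eqref{lip} and Taylor's formula
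give
\begin{equation}\label{close}
\sum_{Q\in\cD_j}|h_Q(P')-g_Q(P)|
\le C2^{(m+1)j}\big(\delta_j^{\ell+1}+\rho_j\big)\le C2^{-j}.
\end{equation}
Let $G_j=\sum h_{Q_1}\cdots h_{Q_k}$, summed over the ordered $k$-tuples in
$\cD_j$ whose centres have mutual distances at least $2^{-\beta j}$. Each $h_Q$
depends only on the jet at $x_Q$. Hence Claims~\ref{c2} and~\ref{c1} give
\begin{equation}\label{moment}
\int_{\|P\|\le R+1}G_j\,dP\le C2^{\beta A_*j}\,2^{-ckj}\le C2^{j-ckj}.
\end{equation}

Let $j$ be large, $P\in B_j(R)$ and $\|P'-P\|\le\rho_j$. Given fewer than $k$
cubes of $\cD_j$, the cubes whose centres are closer than $2^{-\beta j}$ to one
of their centres form a thin family. By \eqref{close} and $c<1$, the remaining
cubes contribute at least $\frac122^{-cj/2}$ to $\sum_Qh_Q(P')$. Summing
successively over $Q_k,\dots,Q_1$, we obtain $G_j(P')\ge2^{-k}2^{-ckj/2}$.

By \eqref{moment}, the $\rho_j$-neighbourhood of $B_j(R)$ therefore has volume at
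most $C2^{j-ckj/2}\le C\rho_j^{q+m}$. So $B_j(R)$ is covered by
$C\rho_j^{q+m-N}$ balls of radius $2\rho_j$.

If $\|P\|\le R$, then $e_Q(P-t)=0$ for $t$ outside a bounded set depending only
on $R$. Thus the $P$ with $\|P\|\le R$ for which the conclusion fails at level
$j$ lie in translates of the sets $B_j(R')$ by a bounded set of constant
polynomials, for some $R'$. They are covered by $C\rho_j^{q-N}$ balls of radius
$3\rho_j$. Those for which it fails at infinitely many levels form a set of
dimension at most $N-q$. Take the union over $R\in\mathbb N$.
\end{proof}

\subsection{Survival of the fibres}
\begin{proof}[\textbf{Proof of Theorem~\ref{TB}}]
Fix $P$ as in Claim~\ref{c3}, and fix $\gamma>0$ with
$2\gamma<\min\{c/2,\beta s'\}$. Consider the continuous functions
\[
\eps_j(t)=\sum_{Q\in\cD_j}e_Q(P-t),\qquad p_j(t)=\nu_j^{P-t}(\RR^n).
\]
By Claim~\ref{c3}, the bound $\bar e_Q\le3|\mu_Q|$ and \eqref{column}, for large
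$j$ we have
\[
\int\eps_j(t)\,dt\le2^{-cj/2}+C2^{-\beta s'j}\le2^{-2\gamma j}.
\]
Hence $2^{\gamma j}\eps_j(t)\to0$ for almost every $t$. The $p_j$ are probability
densities and $|p_{j+1}-p_j|\le\eps_j$. So they converge, in $L^1$ and almost
everywhere, to a probability density. We can therefore choose $t_0$ and $p>0$
such that $p_j(t_0)>4p$ and $\eps_j(t_0)<2^{-\gamma j}$ for all large $j$.

Put $i(j)=\lfloor\beta j/\theta\rfloor<j$. Since
$\delta_{i(j)}\ge\frac122^{-\beta j}$, a thin family in $\cD_j$ is covered by at
most $C$ cubes of $\cD_{i(j)}$. Let $J\ge j_0$ be large, and choose $J'\ge J$ so
that $i(j)\ge J$ for $j>J'$. The set
\[
U=\big\{t:\ p_J(t)>4p,\ \ \eps_j(t)<2^{-\gamma j}\text{ for }J\le j\le J'\big\}
\]
is open and contains $t_0$. We show that it has the required property if $J$ is
large enough.

Fix $t\in U$, and write $\nu_j=\nu_j^{P-t}$. Let $\cX_j=\emptyset$ for
$J\le j\le J'$, and $\cX_j=\cX_j(t)$ for $j>J'$. Then
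\begin{equation}\label{small}
\sum_{Q\in\cD_j\setminus\cX_j}e_Q(P-t)\le2^{-\gamma j}
\qquad\text{for all }j\ge J .
\end{equation}
Call $Q\in\cD_j$ \emph{heavy} if $\nu_j(Q)>\delta_j^s$. By \eqref{small}, the
heavy cubes outside $\cX_j$ have total $\nu_j$-mass at most $2^{-\gamma j}$. Let
$K_{J-1}=[0,1)^n$. For $j\ge J$, obtain $K_j$ from $K_{j-1}$ by removing the
cubes of $\cX_j$ and the heavy cubes of $\cD_j$. Thus $K_j$ is a union of cubes
of $\cD_j\setminus\cX_j$.

\begin{claim}\label{c4}
Let $J\le i<j$. Let $\cG$ be a family of pairwise disjoint cubes
$Q\in\cD_{l(Q)}$ with $i\le l(Q)<j$. Then
\[
\nu_j\Big(K_{j-1}\cap\bigcup\cG\Big)
\le\sum_{Q\in\cG}\delta_{l(Q)}^s+\sum_{l\ge i}2^{-\gamma l}.
\]
\end{claim}

Indeed, the sets $K_l$ decrease, so for $Q\in\cG$
\[
\nu_j(Q\cap K_{j-1})\le\nu_{l(Q)}(Q\cap K_{l(Q)})
+\sum_{l=l(Q)}^{j-1}\big|\nu_{l+1}(Q\cap K_l)-\nu_l(Q\cap K_l)\big| .
\]
The first term is at most $\delta_{l(Q)}^s$, because $Q$ either misses $K_{l(Q)}$
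or is not heavy. For fixed $l$, the sets $Q\cap K_l$ with $l(Q)\le l$ are
disjoint unions of cubes of $\cD_l\setminus\cX_l$. Summing over $Q$ and using
\eqref{small} proves the claim.

\begin{claim}\label{c5}
If $J$ is large enough, then $\nu_j(K_j)\ge3p$ for all $t\in U$ and all $j\ge J$.
\end{claim}

We have $\nu_J(K_J)\ge4p-2^{-\gamma J}$. For $j>J$, \eqref{small} gives
\[
\nu_j(K_j)\ge\nu_{j-1}(K_{j-1})-2^{-\gamma(j-1)}-2^{-\gamma j}
-\nu_j\Big(K_{j-1}\cap\bigcup\cX_j\Big).
\]
The last term vanishes for $j\le J'$. For $j>J'$, cover $\cX_j$ by at most $C$
cubes of $\cD_{i(j)}$. Claim~\ref{c4} then bounds this term by
$C(\delta_{i(j)}^s+2^{-\gamma i(j)})$. All the losses decay exponentially in $j$,
with constants independent of $t$ and $J$. Their sum is less than $p$ when $J$ is
large, which proves the claim.

\medskip
Finally, let $F_t=\{x:(x,t-P(x))\in\supp\mu\}$. This set is compact, and every
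neighbourhood of it contains $\supp\nu_j$ for all large $j$. Suppose that
$\cH^s(F_t)=0$; this includes the case $F_t=\emptyset$. Choose $i\ge J$ with
$\sum_{l\ge i}2^{-\gamma l}<p$. Some neighbourhood of $F_t$ in $[0,1)^n$ is
covered by a finite disjoint family $\cG$ of cubes of levels at least $i$, with
$\sum_{\cG}\delta_{l(Q)}^s<p$. For large $j$, Claim~\ref{c4} gives
$\nu_j(K_j)\le\nu_j(K_{j-1})<2p$, contradicting Claim~\ref{c5}. Hence
$\dim F_t\ge s$. Since $F_t$ is contained in the projection of
$E\cap\pi_P^{-1}(t)$ to $\RR^n$, the theorem follows.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{TC}}]
Apply Theorem~\ref{TB} to the graph of $f$, whose dimension is at least $\dim E$,
and to $B\times A$, whose dimension is at least $\dim A+\dim B$.
\end{proof}

\begin{Rem}
Let $n=m=1$. Degree $1$ does not suffice. Take a Borel null set containing a line
of every slope, and let $E$ be the complement of the union of its rational
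translates. Then $\pi_P(E)$ has empty interior for every affine $P$.

Nor can ``almost every'' be replaced by ``generic''. Remove from a closed square
thin open neighbourhoods of all the curves $\{\pi_P=t\}$ with $P$ and $t$
rational, leaving a compact set $E$ of positive area. For every $D$, the set of
$P\in\cP_D$ with $\pi_P(E)\cap\mathbb Q=\emptyset$ is residual.
\end{Rem}

\section{Lagrange and Markov spectra: proof of Theorem~\ref{TA}}\label{S4}

\subsection{Maxima along pieces of orbit}
Let $H$ be of finite type. A \emph{window} is a compact interval $I$ with
rational endpoints in the case of flows, and a single integer in the case of
diffeomorphisms. Put
\[
f_I(z)=\max_{u\in I}f(\phi^uz),\qquad z\in S .
\]
Let $E\subset\widehat H$ be compact. We call $(E,I)$ \emph{small} if $E$ lies in
a chart of $S$ and $(z,u)\mapsto\phi^uz$ is an embedding of a neighbourhood of
$E\times I$. This holds as soon as the diameters of $E$ and $I$ are below a
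constant depending only on $H$.

\begin{Le}\label{window}
Let $(E,I)$ be small.
\begin{itemize}
\item[(a)] If $\dim E>1$, then $f_I(E)$ contains an interval for almost every
$f$.
\item[(b)] If $\cH^1(E)<\infty$ and $E$ is purely $1$-unrectifiable, then
$f_I(E)$ has measure zero for almost every $f$.
\end{itemize}
\end{Le}

\begin{proof}
The compact set $f_I(E)$ depends continuously on $f$. So the two conditions on
$f$ are $F_\sigma$ and $G_\delta$, respectively. Identify the chart with an open
subset of $\RR^n$. Multiplying by a cutoff function in the flow box, we obtain a
linear map $\Phi:\cP_D\to C^r(M)$ with $\Phi(P)(\phi^uz)=P(z)$ for $z\in E$ and
$u\in I$. Then
\[
(f+\Phi(P))_I=f_I+P\qquad\text{on }E .
\]
Now (a) follows from Corollary~\ref{TC}(a) with $m=1$.

For (b) take $D=1$. Since $f_I$ is Lipschitz, its graph over $E$ is purely
unrectifiable and has finite $\cH^1$ measure. By the Besicovitch--Federer theorem
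\cite[Theorem 18.1]{Ma}, almost all its projections to lines have measure zero.
This says that $(f_I+P)(E)$ has measure zero for almost every $P\in\cP_1$.
\end{proof}

\subsection{Intervals in the spectra}
The way of placing an image inside the spectrum in the next proof is that of
\cite{Ha,MR}: the orbit makes one high excursion and stays lower at all other
times.

\begin{Pro}\label{intervals}
Let $H$ be of finite type. Let $H^-,H^+\subset H$ be the horseshoes given by two
infinite irreducible components $\Sigma^-,\Sigma^+$ of $\Sigma$, possibly equal,
such that some admissible word leads from $\Sigma^-$ to $\Sigma^+$. Suppose that
\[
d^-(H^-)+d^+(H^+)>1 .
\]
Then $\cM(H,f)$ contains an interval for almost every $f$. If $H^-=H^+$, then for
almost every $f$ the set $\cL(H^+,f)$ contains intervals arbitrarily close to
$\max_{H^+}f$.
\end{Pro}

\begin{proof}
Choose $0<u^\pm<d^\pm(H^\pm)$ with $u^-+u^+>1$. By \eqref{maj} there are ergodic
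measures $\nu^\pm$ on $H^\pm$ and majorants $g^\pm$ such that
$u^\pm\int g^\pm d\nu^\pm<h(\nu^\pm)$. Put
\[
\alpha^\pm(\omega)=\int_0^{\tau(\omega)}g^\pm(\phi^t\iota\omega)\,dt .
\]
By Abramov's formula and the variational principle, the potential
$-u^\pm\alpha^\pm$ has positive pressure on $\Sigma^\pm$.

\medskip\noindent\textbf{Step 1: nearby points have long common itineraries.}
There is $c_0>0$ such that, for $\omega,\omega'\in\Sigma$ and $N\ge1$,
\begin{equation}\label{sep}
\begin{aligned}
d(\iota\omega,\iota\omega')
 <c_0\exp\Big(-\sum_{i=0}^{N-1}\alpha^+(\sigma^i\omega)\Big)
&\ \Longrightarrow\ \omega_i=\omega_i'\quad(0\le i\le N),\\
d(\iota\omega,\iota\omega')
 <c_0\exp\Big(-\sum_{i=1}^{N}\alpha^-(\sigma^{-i}\omega)\Big)
&\ \Longrightarrow\ \omega_{-i}=\omega_{-i}'\quad(0\le i\le N).
\end{aligned}
\end{equation}
Indeed, by uniform continuity there is $\eps_1>0$ such that
$d(\phi^Tx,\phi^Ty)\le e^{Tg^+(x)}d(x,y)$ whenever $d(x,y)\le\eps_1$. Iterate
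this from each starting time in $[0,T)$, and take the geometric mean of the
resulting bounds. As long as the two orbits remain $\eps_1$-close, we get
\[
d(\phi^tx,\phi^ty)\le C\exp\Big(\int_0^tg^+(\phi^ux)\,du\Big)\,d(x,y).
\]
So, if $c_0$ is small, the orbits of $\iota\omega$ and $\iota\omega'$ stay as
close as we wish up to the $N$-th return. They then cross $\widehat H$ at nearly
the same times and in the same $1$-cylinders. The second implication is
symmetric.

\medskip\noindent\textbf{Step 2: a countable family of sets of dimension greater
than $1$.}
Fix a symbol $a^\pm$ of $\Sigma^\pm$. A \emph{loop} in $\Sigma^\pm$ is an
admissible word which begins with $a^\pm$ and can be followed by $a^\pm$. Let
$\alpha^\pm(b)$ be the maximum, over the cylinder of a loop $b$, of the Birkhoff
sum of $\alpha^\pm$ of length $|b|$.

Fix loops $w^\pm$. The pressure is the growth rate of the partition sums over
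loops, and it is positive. Hence, for every large multiple $N$ of the periods of
$\Sigma^\pm$, the sets
\[
\cB^\pm=\{w^\pm v:\ v\text{ is a loop of length }N\text{ in }\Sigma^\pm\}
\]
satisfy $\sum_{b\in\cB^\pm}e^{-u^\pm\alpha^\pm(b)}\ge1$. So there are probability
vectors on $\cB^\pm$ with $0<p^\pm(b)\le e^{-u^\pm\alpha^\pm(b)}$. Let
$\mathbf c$ be an admissible word which begins with $a^-$ and can be followed by
$a^+$. Consider
\[
Z=\{\cdots b_{-2}\,b_{-1}\,\mathbf c\;b_1\,b_2\cdots:\
b_{-i}\in\cB^-,\ b_i\in\cB^+\}\subset\Sigma ,
\]
where $\mathbf c$ starts at position $0$. Give $Z$ the product measure.

Let $\omega\in Z$ and let $\rho$ be small. Take the largest $l$ such that $\rho$
is below the first threshold in \eqref{sep} for the word
$\mathbf c\,b_1\cdots b_l$. Every $\omega'\in Z$ with
$d(\iota\omega,\iota\omega')\le\rho$ has the same blocks $b_1,\dots,b_l$. By the
maximality of $l$,
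\[
p^+(b_1)\cdots p^+(b_l)\le C\rho^{u^+}.
\]
The same argument applies to the past. So the image of the product measure gives
mass at most $C\rho^{u^-+u^+}$ to balls of radius $\rho$. Consequently
$\dim\iota(Z')>1$ for every non-empty cylinder $Z'$ of $Z$.

There are countably many choices of $w^\pm$, $N$, $\mathbf c$, $Z'$ and of a
window $I$. By Lemma~\ref{window}(a) and Section~\ref{prev}, almost every $f$ has
the following two properties.
\begin{itemize}
\item The set $f_I(\iota Z')$ contains an interval whenever $(\iota Z',I)$ is
small.
\item The function $f$ has a unique maximum point on each of $H^-$ and $H^+$.
\end{itemize}
Fix such an $f$.

\medskip\noindent\textbf{Step 3: the Markov spectrum.}
Let the maximum point on $H^\pm$ lie on the orbit of $\iota\omega^\pm$. Let
$Y^\pm$ be a minimal subset of the orbit closure of $\omega^\pm$. As $\Sigma^\pm$
is not minimal, some word, and hence some loop $w^\pm$, does not occur in
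$Y^\pm$. Form $\cB^\pm$ with these loops. Let $\Omega^\pm$ be the subshift of all
shifts of bi-infinite concatenations of words of $\cB^\pm$.

The word $w^\pm$ occurs in every element of $\Omega^\pm$, so
$\Omega^\pm\cap Y^\pm=\emptyset$. Hence $\omega^\pm\notin\Omega^\pm$. Let $K^\pm$
be the compact invariant set coded by $\Omega^\pm$. Uniqueness of the maxima
gives
\[
m_0:=\max_{K^-\cup K^+}f<m_1:=\max_{H^-\cup H^+}f .
\]
Let $0<\eps<m_1-m_0$. Choose $\mathbf c$ containing long central blocks of
$\omega^-$ and of $\omega^+$. Then $f$ exceeds $m_1-\eps$ somewhere on the orbit
of each point of $\iota Z$. On the other hand, $\phi^t(\iota Z)$ approaches
$K^\pm$ uniformly as $t\to\pm\infty$. So there is $T_1$ such that, for all
$z\in\iota Z$, the supremum $\sup_tf(\phi^tz)$ is attained in $[-T_1,T_1]$.

Cover $[-T_1,T_1]$ by finitely many short windows $I$. The closed sets
\[
\big\{\omega\in Z:\ \sup_tf(\phi^t\iota\omega)=f_I(\iota\omega)\big\}
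\]
cover $Z$. So one of them contains a cylinder $Z'$, which we take small. Then
$f_I(\iota Z')\subset\cM(H,f)\cap(m_1-\eps,\infty)$, and this set contains an
interval.

\medskip\noindent\textbf{Step 4: the Lagrange spectrum.}
If $H^-=H^+$, make the same choices on both sides. Thus $\cB^-=\cB^+$, and
$\mathbf c$ is a loop. Given $\omega=\cdots b_{-1}\mathbf c\,b_1\cdots\in Z'$,
let $\tilde\omega\in\Sigma^+$ have as its future the concatenation of the words
\[
b_{-l}\cdots b_{-1}\,\mathbf c\;b_1\cdots b_l,\qquad l=1,2,\dots
\]
The forward limit set of $\tilde\omega$ contains $\omega$, and it consists of
shifts of $\omega$ and of elements of $\Omega^+$. Since
$f_I(\iota\omega)>m_0$, we get
\[
\limsup_{t\to+\infty}f(\phi^t\iota\tilde\omega)=f_I(\iota\omega).
\]
Thus $f_I(\iota Z')\subset\cL(H^+,f)\cap(m_1-\eps,m_1]$, and $\eps$ is
arbitrarily small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{TA}}]
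Apply Proposition~\ref{intervals} to the horseshoe $H\subset\Lambda$ of
Lemma~\ref{fat}, and use
$\cL(H,f)\subset\cL(\Lambda,f)\subset\cM(\Lambda,f)$.

If $\mu$ is an SRB measure with a positive exponent, then $h(\mu)$ is the sum of
its positive exponents \cite{LS}. So $h(\mu)\ge\lambda^+(\mu)>0$. Also
$\lambda^-(\mu)$ is finite, and it is positive by Ruelle's inequality for the
inverse. Hence \eqref{hyp} holds.
\end{proof}

\section{Phase transition: proof of Theorem~\ref{TD}}\label{S5}

Now $S$ is a surface. We use the following facts about a horseshoe $H$; see
\cite{MM} and \cite[Chapter 4 and Appendix 1]{PT}. The set $\widehat H$ is
locally bi-Lipschitz to the product of its stable and unstable Cantor sets. These
are regular Cantor sets. They are Ahlfors regular, of dimensions $d^-(H)$ and
$d^+(H)$, and both numbers lie in $(0,1)$. For a periodic orbit $d^\pm=0$.

\begin{proof}[\textbf{Proof of Theorem~\ref{TD}(a)}]
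Let $\mathcal F$ be the countable family of subsets of finite type of $H$ defined
by a list of allowed words of some fixed length. For $H'\in\mathcal F$, let
$\Delta_{\cM}(H')$ be the maximum of $d^-(H^-)+d^+(H^+)$ over the pairs of
irreducible components of $H'$ such that $H^-$ leads to $H^+$. Let
$\Delta_{\cL}(H')$ be the same maximum over the pairs with $H^-=H^+$. Put
\[
t_{\cM}=\inf\Big\{\max_{H'}f:\Delta_{\cM}(H')>1\Big\},\qquad
t_{\cL}=\inf\Big\{\max_{H'}f:\Delta_{\cL}(H')>1\Big\}.
\]
Both are finite, because $\Delta_{\cL}(H)=\dim\widehat H>1$. Since $d^\pm<1$, a
pair with sum greater than $1$ consists of horseshoes. So
Proposition~\ref{intervals} applies to it. For almost every $f$, therefore,
$\cM(H,f)\cap(-\infty,t)$ contains an interval for every $t>t_{\cM}$, and
$\cL(H,f)\cap(-\infty,t)$ contains an interval for every $t>t_{\cL}$. It remains
to show that the spectra have measure zero below these thresholds.

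Suppose that $\Delta_{\cM}(H')\le1$. Every sequence coding a point of $H'$
eventually stays in one component in the past, and in one component in the
future. Fixing the central word, we write $\widehat{H'}$ as a countable union of
small compact sets. Each is bi-Lipschitz to a product $C^-\times C^+$ of points
or pieces of regular Cantor sets, with
\[
\dim C^\pm<1,\qquad \dim C^-+\dim C^+\le1 .
\]
Such a product has finite $\cH^1$ measure, by Ahlfors regularity. It is purely
unrectifiable, because both coordinate projections have measure zero. By
Lemma~\ref{window}(b), for almost every $f$,
\begin{equation}\label{null}
\bigcup_If_I(\widehat{H'})\ \text{ has measure zero whenever }H'\in\mathcal F
\text{ and }\Delta_{\cM}(H')\le1 ,
\end{equation}
where the union is over all short windows.

Let $H_t$ be the union of the orbits of $H$ along which $f\le t$, and suppose
that it is non-empty. Let $H_t^N\in\mathcal F$ be defined by the words of length
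$N$ which occur in $H_t$. These sets decrease to $H_t$. If $t<t_{\cM}$, then
$\max_{H_t^N}f<t_{\cM}$ for large $N$, and so $\Delta_{\cM}(H_t^N)\le1$. Each
Markov value at most $t$ is the maximum of $f$ on an orbit closure contained in
$H_t$. It therefore equals $f_I(z)$ for some $z\in\widehat{H_t^N}$ and some short
window $I$. By \eqref{null}, these values have measure zero.

If $t<t_{\cL}$, then in the same way $\Delta_{\cL}(H_t^N)\le1$ for large $N$.
Each Lagrange value at most $t$ is the maximum of $f$ on a compact chain
transitive subset of $H_t$. This subset lies in one irreducible component $H'$ of
$H_t^N$, and $\Delta_{\cM}(H')=\Delta_{\cL}(H')\le1$. We conclude again by
\eqref{null}.
\end{proof}

\begin{Rem}\label{sharp}
If $\dim\widehat H\le1$, then \eqref{null} applies to $H$ itself, and both
spectra have measure zero for almost every $f$. An affine horseshoe with two
branches, expansion $4$ and contraction $1/4$ has dimension $1$, and its measure
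of maximal entropy gives equality in \eqref{hyp}. So the strict inequality in
Theorem~\ref{TA} is needed.
\end{Rem}

\begin{proof}[\textbf{Proof of Theorem~\ref{TD}(b)}]
We use the model described in \cite[Section 2]{MPR}. The return map to the
cross-section contracts a foliation. Its quotient $G$ is an expanding map of
$[-\frac12,\frac12]\setminus\{0\}$ with two increasing branches and
$G(0^\mp)=\pm\frac12$. The endpoints $\pm\frac12$ correspond to the two
separatrices of the equilibrium $O$. These are dense, so the endpoints are not
fixed by $G$ and their orbits never hit $0$. Let $k_-<k_+$ be their itineraries
in $\{0,1\}^{\mathbb N}$, ordered lexicographically.

Let $\Sigma_N\subset\{0,1\}^{\ZZ}$ consist of the sequences all of whose words of
length $N$ lie strictly between the initial $N$-words of $k_-$ and $k_+$. By
kneading theory \cite{HS} and the contraction of the leaves, each such sequence
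is the itinerary of exactly one point of $\Lambda$ in the cross-section. The
orbits of these points stay away from $O$. So $\Sigma_N$ codes a hyperbolic set
$H_N\subset\Lambda$ of finite type.

Conversely, let $K\subset\Lambda$ be compact and invariant with $O\notin K$. Its
projection to the interval stays away from $0$, and hence also from
$\pm\frac12$. Since $G$ is expanding, $K\subset H_N$ for some $N$.

Let $\mathcal F$ now consist of the subsets of finite type of all the $H_N$, and
define $t_{\cL}$ as before. The attractor has a hyperbolic SRB measure
\cite{APPV}, so $t_{\cL}$ is finite by Lemma~\ref{fat}. By
Proposition~\ref{intervals}, for almost every $f$ the set
$\cL(\Lambda,f)\cap(-\infty,t)$ contains an interval for all $t>t_{\cL}$.

A Lagrange value is the maximum of $f$ on the forward limit set $K$ of an orbit.
If $O\in K$, then either $K=\{O\}$, or $K$ contains a separatrix and so equals
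$\Lambda$. This accounts for at most two values. Otherwise $K$ is a chain
transitive subset of some $H_N$. The last paragraph of the proof of (a) uses
\eqref{null} only for irreducible sets, so it applies to each $H_N$. It shows
that, for almost every $f$, the values below $t_{\cL}$ obtained in this way have
measure zero.
\end{proof}

\end{document}
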